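\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand\bfC{\mathbf C}
\newcommand\bfP{\mathbf P}
\newcommand\bfQ{\mathbf Q}
\newcommand\bfR{\mathbf R}
\newcommand\bfZ{\mathbf Z}
\newcommand\bfF{\mathbf F}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\al{\alpha}
\newcommand\si{\sigma}
\newcommand\Si{\Sigma}
\newcommand\vphi{\varphi}
\newcommand\wtl{\widetilde}
\newcommand\PSL{\mathrm{PSL}_2}
\newcommand\SL{\mathrm{SL}_2}
\newcommand\tr{\operatorname{tr}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\orb{\pi_1^{\mathrm{orb}}}

\begin{document}

\title[Rank two representations and curves of torus type]
{Rank two representations of plane curve groups and curves of torus type}
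\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible plane curve of any degree with only nodes and cusps is of torus type if and only if the fundamental group of its complement has a Zariski dense representation in $\PSL(\bfC)$. For irreducible curves with simple or unibranch singularities, every such representation either comes from a torus decomposition or has its trace field in a cyclotomic field which depends only on the types of the singularities. Both results rest on a local-global principle valid for all plane curves: a Zariski dense representation which does not come from a pencil is determined by its restrictions to the singular points.
\end{abstract}
\maketitle

\section{Introduction}
Let $C:F(X,Y,Z)=0$ be an irreducible curve in $\bfP^2$ and put $G=\pi_1(\bfP^2-C)$. Recall that $C$ is of {\em torus type $(p,q)$}, for coprime integers $p,q\ge 2$, if $F=f^q+g^p$ with homogeneous polynomials $f,g$. Each such {\em torus decomposition} gives a surjection $G\to\bfZ_p*\bfZ_q$. For the generic sextic of type $(2,3)$ this is an isomorphism by Zariski \cite{Za}. Oka and Pho \cite{OP} showed that it remains one for all irreducible tame sextics outside a single family.

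The converse problem is to recognize the torus type from the group. Oka conjectured that an irreducible sextic with non-trivial Alexander polynomial is of torus type, and Degtyarev \cite{Deg} proved this. For curves of higher degree with nodes and cusps, Cogolludo-Agust\'{\i}n and Libgober \cite{CL} showed that the Alexander polynomial detects the weaker relation $Fh^6=f^3+g^2$. The other basic fact about this polynomial is Libgober's theorem \cite{Li} that it divides the product of the local Alexander polynomials. In particular its roots lie in a cyclotomic field determined by the types of the singularities, whatever the degree of $C$.

The Alexander polynomial describes the representations of $G$ by triangular matrices of size two. This paper treats the representations in $\PSL(\bfC)$ with Zariski dense image. By Corlette--Simpson \cite{CS} and Loray--Pereira--Touzet \cite{LPT}, such representations come either from pencils or from Shimura varieties covered by a polydisk. The second case does occur for plane curves (see \cite{Co}), and the general theory does not say which Shimura varieties or number fields are possible. We show that they are controlled by the singular points.

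In \S 2, we collect what is needed on pencils and on period maps.

In \S 3, we attach to a period map a nef class of square zero, and we prove a key lemma (Lemma \ref{key}): apart from pencils, this class determines the representation. The local-global principle (Theorem \ref{local-global}) follows. It holds for every reduced plane curve.

In \S 4, we prove the main results. Let $\Si$ be a finite set of types of simple or unibranch singularities. Theorem \ref{main} gives an integer $n=n(\Si)$ such that, for an irreducible curve of any degree with any number of singular points of these types, every Zariski dense $\rho:G\to\PSL(\bfC)$ either comes from a torus decomposition or satisfies
\[
\tr^2\rho(\gamma)\in\bfQ(e^{2\pi i/n})\quad\text{for all }\gamma\in G .
\]
For curves with nodes and cusps only the first case occurs (Theorem \ref{cusps}). Thus for these curves Oka's conjecture has a non-abelian form which holds in every degree:
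\[
F=f^3+g^2\iff G\text{ has a Zariski dense representation in }\PSL(\bfC).
\]
We do not compute $n(\Si)$, and we do not know whether Theorem \ref{main} extends to arbitrary singularities.

In \S 5, we construct an irreducible curve of degree $15$ with singularities $\{15A_1,15A_2,15A_4\}$ which is not of torus type but has a Zariski dense representation (Theorem \ref{example}). So the second case of Theorem \ref{main} occurs, and Theorem \ref{cusps} fails once $A_4$ is allowed.

\section{Pencils and period maps}
In \S 2 and \S 3, $C$ is any reduced curve of degree $d$ unless otherwise stated. We put $U=\bfP^2-C$ and $G=\pi_1(U)$.

\subsection{Dense representations}
All representations take values in $\PSL(\bfC)$ unless otherwise stated, and {\em dense} means Zariski dense. The {\em character} of $\rho$ is $\chi_\rho(\gamma)=\tr^2\rho(\gamma)$, and the {\em trace field} $K(\rho)$ is generated over $\bfQ$ by its values. For $\si\in\Aut(\bfC)$ we have the Galois conjugate $\rho^\si$. We call $\rho$ {\em unitary} if its image is bounded. The following facts are standard.
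\begin{enumerate}
\item[(D1)] A subgroup is dense if and only if it is not virtually solvable. A dense subgroup has trivial centralizer, no fixed point on $\bfP^1$ and at most one invariant circle. Its non-trivial normal subgroups are dense.
\item[(D2)] If $\rho$ is dense and $\chi_\rho=\chi_{\rho'}$, then $\rho'$ is conjugate to $\rho$. (Compare the adjoint representations.)
\item[(D3)] For $A,B\in\SL(\bfC)$, the trace of any word in $A,B$ is an integral polynomial in $x=\tr A$, $y=\tr B$, $z=\tr AB$. In particular $\tr[A,B]=x^2+y^2+z^2-xyz-2$.
\end{enumerate}

\subsection{Resolution}
Let $\pi:X\to\bfP^2$ be the minimal sequence of blow-ups in which every singular point of $C$ is blown up and $D=\pi^{-1}(C)$ is a simple normal crossing divisor. We write $H$ for the pull-back of the class of a line, $\wtl C$ for the strict transform of $C$, and $\mu_Z\in G$ for a meridian of a component $Z$ of $D$. A representation of $G$ is {\em quasi-unipotent} if the image of each $\mu_Z$ is unipotent or of finite order.

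The letter $E$ always denotes an exceptional curve of $\pi$. Let $E^\circ$ be $E$ minus the other components of $D$. The number $v(E)$ of removed points is the {\em valence} of $E$. Let $G(E)$ be the fundamental group of the boundary of a thin tube around $E^\circ$. It maps to $G$ through the local fundamental group $G_P$ of the singular point $P=\pi(E)$. The meridian $\mu_E$ is central in $G(E)$, and the quotient by it is $\pi_1(E^\circ)$. So if $\rho(\mu_E)=1$, we get a representation $\rho_E$ of $\pi_1(E^\circ)$.

A singular point is called {\em trivalent} if $v(E)\le3$ for all $E$ over it. This depends only on its topological type. All simple singularities and all unibranch singularities are trivalent.

\subsection{Pencils}
A pencil $\vphi:\bfP^2\dashrightarrow\bfP^1$ is {\em primitive} if its general member is irreducible. By a fiber we mean a member minus $C$ and minus the base points. We say that $\rho$ {\em comes from} the primitive pencil $\vphi$ if it is trivial on the fundamental group of a general fiber. This property is preserved by Galois conjugation.

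\begin{Lemma}\label{criterion}
Let $\rho$ be dense. Suppose there is a non-constant rational function on $\bfP^2$ such that $\rho$ is not dense on the components of its general fibers. Then $\rho$ comes from a pencil.
\end{Lemma}
\begin{proof}
By Stein factorization we may assume that the function is a primitive pencil. Over a Zariski open set of $\bfP^1$ it is a topological fibration, and the fundamental group of the total space surjects onto $G$. So the image of the group of a general fiber is normal in $\rho(G)$. It is trivial by (D1).
\end{proof}

Let $\rho$ come from $\vphi$. Let $S\subset\bfP^1$ be the set of points with non-empty fiber. We give $s\in S$ the multiplicity $m_s$, the greatest common divisor of the multiplicities of the components of its fiber. Then $\vphi$ induces a surjection $G\to\orb(S)$, and $\rho$ factors through it. Indeed $\rho$ is induced from $\pi_1(S^\circ)$ for a Zariski open set $S^\circ\subset S$. A small loop around a component of multiplicity $m$ of the fiber over $s$ is trivial in $G$, and it maps to the $m$-th power of a loop around $s$.

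\begin{Lemma}\label{pencil}
Let $\rho$ be dense and come from the primitive pencil $\vphi$.
\begin{enumerate}
\item $\vphi\circ\pi:X\to\bfP^1$ is a morphism. It is non-constant on at least one exceptional curve $E$, and $\rho$ is dense on $G(E)$ for each such $E$.
\item Assume that $C$ is irreducible. Then the pencil is spanned by two polynomials $f^q$, $g^p$ with coprime $p,q\ge2$, and one of the following holds.
\begin{enumerate}
\item $F=f^q+g^p$ and $\orb(S)=\bfZ_p*\bfZ_q$.
\item $F^kh^r=f^q+g^p$, where $k\ge1$ and $h$ is non-constant and prime to $F$, and $\orb(S)$ is the hyperbolic triangle group of type $(p,q,r)$.
\end{enumerate}
\item In case {\rm (b)}, the integers $p,q,r$ are bounded by a constant which depends only on the set of topological types of the singular points of $C$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $Z$ be an exceptional curve, on $X$ or on a further blow-up, which dominates $\bfP^1$. A Zariski open part of $Z$ is a finite unramified covering of a Zariski open part of $S$, and its loops can be pushed off $Z$ into $U$. So the loops of $U$ close to $Z$ give a subgroup of finite index in $\rho(G)$, which is dense. The local fundamental group of $U$ at a point of $X$ is abelian, so $Z$ cannot lie over a point of $X$. Hence $\vphi\circ\pi$ is a morphism. Since $\vphi$ has a base point, some $E$ dominates $\bfP^1$.

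(2) Call $s\in\bfP^1$ special if $s\notin S$ or $m_s>1$. As $\orb(S)$ is not virtually solvable, $S$ is a hyperbolic orbifold and there are at least three special points. A special member which does not contain $C$ is a multiple curve. A primitive pencil has at most two multiple members, and their multiplicities are coprime, because $\bfP^2$ minus the base points is simply connected (see \cite[\S2.2]{CL}). So there are exactly three special members: $f^q$, $g^p$ and one which contains $C$. If the last one is $F^k$, then $k=1$, since otherwise it would be a third multiple member. This is case (a). Otherwise we are in case (b).

(3) Let $n_E$ be the degree of $\vphi\circ\pi$ on $E$, and assume $n_E>0$. The three special points have at least $n_E+2$ preimages on $E$, by the Hurwitz formula. At the preimages in $E^\circ$, the ramification indices are divisible by $q$, $p$, $r$ respectively. Hence
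\[
v(E)-2\ge n_E\Bigl(1-\frac1p-\frac1q-\frac1r\Bigr)\ge\frac{n_E}{42}.
\]
Write the class of a fiber of $\vphi\circ\pi$ as $aH-\sum_PM_P$, with $M_P$ supported over the singular point $P$. The numbers $n_E$ determine $M_P$. So $-M_P^2\le I$ for a constant $I$ depending only on the types. By (1) every base point $P$ is a singular point of $C$, and $-M_P^2$ is the intersection number at $P$ of two general members. This number is the same for any two distinct members, since they generate the same ideal. Taking $P\in\{f=h=0\}$, we get $pq\le I$ and $r\le I$.
\end{proof}

\subsection{Period maps}
Let $Y$ be a smooth connected quasi-projective variety and let $\rho$ be a representation of $\pi_1(Y)$. A {\em period map} for $\rho$ is a non-constant holomorphic $\rho$-equivariant map $\Phi$ from the universal covering of $Y$ to a $\rho$-invariant open round disk $\Delta\subset\bfP^1$.

By Selberg's lemma, $\rho$ lifts to $\SL(\bfC)$ on a finite unramified covering of $Y$. There a period map is the Hodge filtration of a polarized complex variation of Hodge structure with Hodge numbers $(1,1)$. By \cite[1.11--1.13]{De}, the local system of a polarized complex variation is semisimple, and an irreducible local system carries at most one such variation up to a shift of the indices. Thus {\em a dense representation has at most one period map}. We use these facts only for local systems which are quasi-unipotent at infinity.

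\begin{Lemma}\label{descent}
Let $\rho$ be a dense representation of $\pi_1(Y)$. Suppose that its pull-back to a connected finite unramified covering of a non-empty Zariski open set $Y^\circ\subset Y$ has a period map. Then $\rho$ has a period map.
\end{Lemma}
\begin{proof}
We may assume that the covering is Galois. Let $\Phi$ be the given period map. For $\gamma\in\pi_1(Y^\circ)$, the map $\rho(\gamma)^{-1}\circ\Phi\circ\gamma$ is a period map for the same pull-back, so it equals $\Phi$. By (D1), $\rho(\gamma)$ preserves the circle $\partial\Delta$, and hence $\Delta$. Finally $\Phi$ extends across $Y-Y^\circ$ by the Riemann extension theorem.
\end{proof}

\begin{Theorem}[{\cite[Theorem 1]{CS}, \cite[Theorem A]{LPT}}]\label{CS}
Suppose that a representation $\pi_1(Y)\to\SL(\bfC)$ is Zariski dense and that its projectivization does not factor through a morphism from $Y$ to an orbifold curve. Then it is quasi-unipotent at infinity, its traces are algebraic integers, and it underlies a polarized complex variation of Hodge structure.
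\end{Theorem}

We say that a representation of $G$ is {\em of Hodge type} if it is dense, quasi-unipotent and has a period map.

\begin{Proposition}\label{nonpencil}
Let $\rho$ be a dense representation of $G$ which does not come from a pencil. Then $K(\rho)$ is a number field and the values of $\chi_\rho$ are algebraic integers. Each $\rho^\si$ is unitary or of Hodge type, and at least one is of Hodge type.
\end{Proposition}
\begin{proof}
Take a finite Galois covering $U_0\to U$ on which $\rho$ lifts to $\SL(\bfC)$. Suppose that on $U_0$ the representation $\rho$ factors through a morphism $\psi$ to an orbifold curve. Let $\tau$ be a covering transformation. Then $\rho$ is trivial on the general fibers of $\psi\circ\tau$. If a component of such a fiber dominated the target of $\psi$, the image of $\rho$ would be finite. So the covering transformations permute the components of the general fibers of $\psi$. Their images in $U$ are then the components of the general fibers of a rational function, and $\rho$ has finite image on them. This contradicts Lemma \ref{criterion}.

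Therefore Theorem \ref{CS} applies on $U_0$ to every $\rho^\si$. Quasi-unipotence and integrality pass from a power of an element to the element. The field $K(\rho)$ is algebraic and lies in a finitely generated field, so it is a number field. If the variation has a single Hodge type, $\rho^\si$ is unitary. Otherwise it gives a period map on $U_0$, and on $U$ by Lemma \ref{descent}. If all $\rho^\si$ were unitary, the values of $\chi_\rho$ would be integers of $K(\rho)$ with all conjugates in $[0,4]$. There are only finitely many of these, which contradicts density.
\end{proof}

\section{The class of a period map}
In \S 3.1 and \S 3.2, $\rho$ is a representation of $G$ of Hodge type, with period map $\Phi$. The class $L$ constructed below is familiar from the theory of transversely hyperbolic foliations; compare Touzet \cite{To}. We give the construction because we need its exact intersection numbers.

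\subsection{Period maps near the boundary (local)}
Take coordinates $(z_1,z_2)$ at a point of $X$ such that $D\subset\{z_1z_2=0\}$. The monodromies around the two axes are commuting automorphisms of $\Delta$. Either both have finite order, or both are unipotent and not both trivial.

\begin{Lemma}\label{local-form}
In a suitable M\"obius coordinate $w$ on $\Delta$, the map $\Phi$ has one of the following forms, where $h$ is holomorphic at the origin.
\begin{enumerate}
\item[(i)] $\Delta=\{|w|<1\}$ and $\Phi=z_1^{\al_1}z_2^{\al_2}h$, with rational $\al_k\in[0,1)$.
\item[(ii)] $\Delta=\{\operatorname{Im}w>0\}$ and $\Phi=\frac1{2\pi i}(n_1\log z_1+n_2\log z_2)+h$, with real $n_k\ge0$, not both zero.
\end{enumerate}
\end{Lemma}
\begin{proof}
In the first case the monodromies are rotations $w\mapsto e^{2\pi i\al_k}w$. The function $h$ defined by (i) is single-valued and $|h|\le|z_1|^{-\al_1}|z_2|^{-\al_2}$, so it is holomorphic. In the second case they are translations $w\mapsto w+n_k$, and $h$ defined by (ii) is single-valued. Since $e^{i\Phi}$ is bounded, $e^{ih}$ is meromorphic. It has no zeros off the axes and it has a single-valued logarithm there, so it is a unit. Thus $h$ is holomorphic, and $n_k\ge0$ because $\operatorname{Im}\Phi>0$.
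\end{proof}

We put $\al_k=0$ in case (ii). In this way every component $Z$ of $D$ gets a {\em rotation number} $\al_Z\in[0,1)$, and
\begin{equation}\label{trace}
\chi_\rho(\mu_Z)=4\cos^2\pi\al_Z .
\end{equation}
In both cases $d\Phi=z_1^{\al_1}z_2^{\al_2}\eta$, where
\[
\eta=dh+h\sum_k\al_k\frac{dz_k}{z_k}\qquad\text{or}\qquad
\eta=dh+\sum_k\frac{n_k}{2\pi i}\frac{dz_k}{z_k}.
\]
Any two of these local forms $\eta$ differ by a unit where both are defined. So they generate an invertible subsheaf $\cN\subset\Omega^1_X(\log D)$, which need not be saturated.

\subsection{The class $L$ (global)}
Define
\[
L=c_1(\cN)-\sum_Z\al_ZZ\in H^2(X;\bfQ).
\]
Give $d\Phi$ the norm $1-|\Phi|^2$ in case (i), and the corresponding norm $2\operatorname{Im}\Phi$ in case (ii). This comes from the Poincar\'e metric, so it defines a singular metric on $\cN$. Its curvature current is $T+\sum\al_Z[Z]$. Here $T$ is the closed positive current with local potential $-2\log(1-|\Phi|^2)$ or $-2\log\operatorname{Im}\Phi$, with respect to $\frac i{2\pi}\partial\bar\partial$. Thus $T$ represents $L$, and on $U$ it is a constant multiple of the pull-back of the hyperbolic area form.

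\begin{Proposition}\label{class}
The class $L$ is nef, $L\cdot H>0$ and $L^2=0$. Moreover $L\cdot Z=0$ for every component $Z$ of $D$ with $\rho(\mu_Z)\ne1$.
\end{Proposition}
\begin{proof}
Suppose that $\rho(\mu_Z)\neq1$ is unipotent. Then we are in case (ii) all along $Z$, and the residue of $\eta$ along $Z$ vanishes nowhere. So $\cN|_Z$ is trivial. The rotation numbers of $Z$ and of its neighbors are zero. Hence $L\cdot Z=0$.

On any other irreducible curve $Z\subset X$ the potentials of $T$ are not identically $-\infty$. So $L\cdot Z$ is the mass of the positive measure $T|_Z$. This proves that $L$ is nef and that $L\cdot H>0$. If $\al_Z>0$, the potentials vanish on $Z$, so $L\cdot Z=0$.

If $L^2>0$, then $L$ is big, and so is $\cN$. But an invertible subsheaf of $\Omega_X^1(\log D)$ has Iitaka dimension at most one by the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV}.
\end{proof}

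We call an exceptional curve $E$ {\em active} if $L\cdot E>0$. There is at least one active curve, since $L$ is not a multiple of $H$. If $\rho(\mu_E)=1$, then $\Phi$ extends across $E^\circ$ and restricts to a $\rho_E$-equivariant map $\Phi_E$. The measure $T|_E$ has no atoms, because its potentials are bounded or grow like $\log\log$. So $L\cdot E$ is a constant multiple of the hyperbolic area of $\Phi_E$ over $E^\circ$. Thus $E$ is active if and only if $\rho(\mu_E)=1$ and $\Phi_E$ is not constant.

\begin{Lemma}\label{active}
\begin{enumerate}
\item If $E$ is active, then $\rho_E$ is dense and not unitary.
\item Let $\rho'$ be another representation of Hodge type, with class $L'$. Suppose that $\rho(\mu_E)=\rho'(\mu_{E'})=1$ and that an isomorphism of curves $E^\circ\cong E'^\circ$ identifies the characters of $\rho_E$ and $\rho'_{E'}$. Then $L\cdot E=L'\cdot E'$.
\item If $E$ is active, then $v(E)\ge3$. If moreover $v(E)=3$, and $\al_1,\al_2,\al_3$ are the rotation numbers at the three punctures of $E^\circ$, then
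\[
L\cdot E=1-\al_1-\al_2-\al_3 .
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Suppose that $\rho_E$ is not dense. On a finite covering of $E^\circ$ it is triangular, and then diagonal by semisimplicity. So it fixes a point of $\Delta$ or two points of $\partial\Delta$. In a suitable coordinate, $|\Phi_E|$ or $\arg\Phi_E$ is a single-valued bounded subharmonic function on an algebraic curve. It is constant, and so is $\Phi_E$, a contradiction. A bounded group preserving $\Delta$ has a fixed point, so $\rho_E$ is not unitary.

(2) We may assume that one of the two curves, say $E$, is active. By (1) and (D2) the two representations are conjugate and dense. Then $\Phi'_{E'}$ is not constant, since there is no fixed point. By uniqueness the two period maps agree, and so do their areas.

(3) The forms $\eta$ have no pole along $E$. Their restrictions give a non-zero homomorphism from $\cN|_E$ to $\Omega_E^1(\log(E-E^\circ))$. Hence
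\[
0<L\cdot E=\deg\cN|_E-\sum\al_i,\qquad \deg\cN|_E\le v(E)-2 .
\]
Thus $v(E)\geq 3$, and $\deg\cN|_E=1$ if $v(E)=3$.
\end{proof}

\subsection{Key lemma}
The second half of the next proof is the usual argument for the uniqueness of a transversely projective structure (compare \cite{Sc}).

\begin{Lemma}\label{key}
Let $\rho,\rho'$ be of Hodge type, with classes $L,L'$. Assume that $\rho$ does not come from a pencil and that $L\cdot L'=0$. Then $\rho'$ is conjugate to $\rho$.
\end{Lemma}
\begin{proof}
The class $L+L'$ is nef of square zero, so its volume is zero. By \cite[Theorem 1.2]{Bo}, the volume of a rational class on $X$ is at least the integral of the square of the absolutely continuous part of any closed positive current in the class. Hence $(T+T')^2=0$ on $U$, that is,
\[
d\Phi\wedge d\Phi'=0 .
\]
Near a general point we can therefore write $\Phi'=\theta(\Phi)$, where $\theta(w)$ is holomorphic and not constant.

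Let $\xi=\partial/\partial x$ for general affine coordinates $(x,y)$, and let $\cS$ be the Schwarzian derivative with respect to $\xi$:
\[
\cS(\Phi)=\xi\Bigl(\frac{\xi^2\Phi}{\xi\Phi}\Bigr)-\frac12\Bigl(\frac{\xi^2\Phi}{\xi\Phi}\Bigr)^2 .
\]
The function $\cS(\Phi)$ is single-valued, and it is meromorphic on $X$ by Lemma \ref{local-form}. So it is rational, and so is
\[
Q:=\cS(\Phi')-\cS(\Phi)=\{\theta,w\}(\Phi)\,(\xi\Phi)^2,
\]
where $\{\theta,w\}$ is the ordinary Schwarzian. If $Q=0$, then $\theta$ is a M\"obius transformation and $\rho'=\theta\rho\theta^{-1}$, as required.

Assume $Q\ne0$. Choose locally a function $t(w)$ with $(dt/dw)^2=\{\theta,w\}$, and put $\tau=t(\Phi)$. Then $(\xi\tau)^2=Q$. So $\cS(\tau)$ is rational, and $(d\tau)^2=Q\,(d\Phi/\xi\Phi)^2$ is single-valued. The rational function
\[
R:=\frac{\cS(\Phi)-\cS(\tau)}Q=\{w,t\}(\tau)
\]
satisfies $dR\wedge d\Phi=0$. If $R$ is not constant, then $\Phi$ is locally constant on its general fibers. The group of each component of such a fiber then fixes a point of $\Delta$, which contradicts Lemma \ref{criterion}. If $R$ is constant, then some M\"obius transform $\Phi_1$ of $\Phi$ equals $\tau$ or $e^{c\tau}$. Hence $(d\Phi_1)^2$ or $(d\Phi_1/\Phi_1)^2$ is single-valued. The monodromy of $\Phi_1$ then consists of maps $w\mapsto\pm w+b$, or of maps $w\mapsto aw^{\pm1}$. This contradicts the density of $\rho$.
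\end{proof}

\begin{Lemma}\label{two}
Let $\rho$ be a dense representation which does not come from a pencil. Then at least two embeddings of $K(\rho)$ give Galois conjugates of Hodge type.
\end{Lemma}
\begin{proof}
Suppose not. By Proposition \ref{nonpencil} we may assume that $\rho$ is of Hodge type and that all other embeddings give unitary representations. The values of $\chi_\rho$ are integers of $K(\rho)$ which lie in $[0,4]$ under all other embeddings, so they form a discrete subset of $\bfR$. A Zariski dense subgroup of $\Aut(\Delta)$ is discrete or topologically dense. Hence $\rho(G)$ is discrete.

Now $\Phi$ induces a non-constant map $U\to\Delta/\rho(G)$. The target has finite topological type, and it has no non-constant bounded subharmonic function because $U$ has none. So it is a compact Riemann surface minus finitely many points. A non-constant meromorphic function on the compact surface pulls back to a meromorphic function on $X$, by Lemma \ref{local-form}. As $\Phi$ is locally constant on its fibers, this contradicts Lemma \ref{criterion}.
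\end{proof}

\subsection{Local-global theorem}
\begin{Theorem}\label{local-global}
Let $C$ be any reduced plane curve, and let $\rho$ be a dense representation of $G$ which does not come from a pencil. Suppose that a representation $\rho'$ has the same character as $\rho$ on the local group $G_P$ of every singular point $P$. Then $\rho'$ is conjugate to $\rho$. In particular, $K(\rho)$ is generated by the values of $\chi_\rho$ on the local groups.
\end{Theorem}
\begin{proof}
Applying one automorphism of $\bfC$ to both representations, we may assume that $\rho$ is of Hodge type. If one of $\rho,\rho'$ is dense on some $G(E)$, then their restrictions to $G(E)$ are conjugate by (D2), and both are trivial on the central element $\mu_E$. Using an active curve of $\rho$, we see that $\rho'$ is dense and not unitary.

We claim that $\rho'$ is of Hodge type. If it does not come from a pencil, this is Proposition \ref{nonpencil}. Suppose that it comes from a pencil with base $S$, and take $E$ as in Lemma \ref{pencil} (1). Then $\rho_E$ is conjugate to the dense representation $\rho'_E$, so $\Phi_E$ is not constant and $\rho'_E$ has a period map. By Lemma \ref{descent} this descends to a Zariski open part of $S$. Pulling it back and using Lemma \ref{descent} again, we get a period map for $\rho'$. Since $G$ is not abelian, $C$ is singular, and each of its components contains a singular point. So each $\mu_Z$ is conjugate into a local group, and $\rho'$ is quasi-unipotent. The claim is proved.

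Let $E$ be any exceptional curve. If it is active for $\rho$ or for $\rho'$, then $L\cdot E=L'\cdot E$ by Lemma \ref{active} (1) and (2). Otherwise both numbers are zero. Thus $L=aH-M$ and $L'=a'H-M$ with the same exceptional part $M$. By Proposition \ref{class}, $a^2=-M^2=a'^2$ and $a,a'>0$. So $L=L'$ and $L\cdot L'=0$, and Lemma \ref{key} applies.

For the last assertion, take $\rho'=\rho^\si$, where $\si$ is any automorphism of $\bfC$ fixing the local values of $\chi_\rho$.
\end{proof}

\section{Representations of the groups of irreducible curves}
From now on $C$ is irreducible. We say that $\rho$ {\em comes from a torus decomposition} if we are in case (a) of Lemma \ref{pencil}, so that $F=f^q+g^p$ and $\rho$ factors through the associated surjection $G\to\bfZ_p*\bfZ_q$. Our main results are the following two theorems.

\begin{Theorem}\label{main}
Let $\Si$ be a finite set of topological types of trivalent singularities. There is an integer $n=n(\Si)$ with the following property. Let $C$ be an irreducible plane curve, of any degree, all of whose singular points have types in $\Si$. Let $\rho:\pi_1(\bfP^2-C)\to\PSL(\bfC)$ be Zariski dense. Then $\rho$ comes from a torus decomposition, or $K(\rho)\subset\bfQ(e^{2\pi i/n})$.
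\end{Theorem}

\begin{Theorem}\label{cusps}
Let $C$ be an irreducible plane curve, of any degree, whose singular points are nodes and ordinary cusps. Then every Zariski dense representation of $\pi_1(\bfP^2-C)$ in $\PSL(\bfC)$ comes from a torus decomposition $F=f^3+g^2$. Moreover the following conditions are equivalent.
\begin{enumerate}
\item $C$ is of torus type $(2,3)$.
\item $\pi_1(\bfP^2-C)$ surjects onto $\PSL(\bfF_\ell)$ for infinitely many primes $\ell$.
\item $\pi_1(\bfP^2-C)$ has a Zariski dense representation in $\PSL(\bfC)$.
\end{enumerate}
\end{Theorem}

The meridian $\mu$ of $C$ generates $G$ as a normal subgroup. So for a representation of Hodge type we have $\rho(\mu)\ne1$, and Proposition \ref{class} gives
\begin{equation}\label{orth}
L\cdot\wtl C=0 .
\end{equation}
We write $\al$ for the rotation number of $\wtl C$. The classes of $\wtl C$ and of the exceptional curves form a basis of $H^2(X;\bfQ)$. We begin with the case of cusps, where the class $L$ can be written down.

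\subsection{Nodes and cusps}
We prove Theorem \ref{cusps}. Over a node there is one exceptional curve, of valence $2$. Over a cusp $P$ there are three curves $E_1,E_2,E_3$, of self-intersection $-3,-2,-1$. Only $E_3$ has valence $3$; it meets $E_1$, $E_2$ and $\wtl C$. Their meridians satisfy $\mu_{E_3}=\mu_{E_1}^3=\mu_{E_2}^2$. The part of $\pi^*C$ over $P$ is $e_P=2E_1+3E_2+6E_3$, and
\[
e_P\cdot E_1=e_P\cdot E_2=0,\quad e_P\cdot E_3=-1,\quad e_P^2=-6,\quad e_P\cdot\wtl C=6 .
\]

\vspace{.2cm}\noindent
(I) {\bf The class $L$.} Let $\rho$ be of Hodge type. Let $\cA$ be the set of cusps at which $\rho(\mu_{E_1})$ has order $3$ and $\rho(\mu_{E_2})$ has order $2$. If $E_3$ is active, then $P\in\cA$, because $\rho_{E_3}$ is not cyclic.

For $P\in\cA$, lift the monodromies of $\rho_{E_3}$ at $E_2$ and $E_1$ to matrices $A$ and $B$. Then $\tr A=0$, and we can choose the signs of the lifts so that $\tr B=1$ and $\tr AB=2\cos\pi\al$. By (D3) the character of $\rho_{E_3}$ is the same for all $P\in\cA$. By Lemma \ref{active} (2), the number $u=L\cdot E_3$ is the same for all $P\in\cA$. It is positive, since an active curve exists. Hence $L=aH-u\sum_{P\in\cA}e_P$ for some $a>0$. The equations (\ref{orth}) and $L^2=0$ read
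\[
ad=6u\,|\cA|,\qquad a^2=6u^2\,|\cA| .
\]
Therefore $a=du$, $|\cA|=d^2/6$, and
\begin{equation}\label{cusp-class}
L=uW,\qquad W:=\pi^*C-\sum_{P\in\cA}e_P .
\end{equation}
Note that $W$ is an effective divisor which contains $\wtl C$ and is supported on $D$, and that $W^2=0$.

\vspace{.2cm}\noindent
(II) {\bf Every dense representation comes from a pencil.} The set $\cA$ is defined by the orders of certain elements, so it is the same for all Galois conjugates of Hodge type. By (\ref{cusp-class}) the product of any two of their classes is zero. If $\rho$ did not come from a pencil, Lemma \ref{two} would give two conjugates of Hodge type with different characters. This contradicts Lemma \ref{key}.

\vspace{.2cm}\noindent
(III) {\bf The pencil is a torus decomposition.} Let a dense representation come from $\vphi$. Let $\rho_0$ be the composition of $G\to\orb(S)$ with the Fuchsian representation which uniformizes the hyperbolic orbifold $S$. It is of Hodge type, with the lift of $\vphi$ as its period map. Apply (I) to $\rho_0$. The period map is constant on the fibers, so $W$ has degree zero on a general fiber of $\vphi\circ\pi$. Thus $W$ is contained in fibers. Since $W^2=0$, Zariski's lemma on the intersection form of a fiber shows that its support is a union of whole fibers. So the fiber through $\wtl C$ lies in $D$, and we are in case (a) of Lemma \ref{pencil}: $F=f^q+g^p$.

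Say $p<q$, and take a point where $f=g=0$. It is a double point of $C$, so $p=2$ and $g$ is a local coordinate there. As $f^q$ vanishes to order at least $q$, the singularity is $A_k$ with $k\ge q-1$. Hence $q=3$. This proves the first assertion and the implication $(3)\Rightarrow(1)$.

\vspace{.2cm}\noindent
(IV) {\bf Finite quotients.} The implication $(1)\Rightarrow(2)$ follows from $\bfZ_2*\bfZ_3\cong\PSL(\bfZ)$. Assume (2). A non-principal ultraproduct of the surjections is a representation of $G$ over a field of characteristic zero. It is defined over a finitely generated subfield, which we embed in $\bfC$. Suppose that it is not dense. Then a subgroup $G_0$ of finite index has a fixed point on the projective line over an algebraic closure. This is a first order condition on finitely many generators of $G_0$, so it holds for infinitely many $\ell$. The simple groups $\PSL(\bfF_\ell)$ would then have solvable subgroups of bounded index, which is impossible. Thus $(2)\Rightarrow(3)$, and Theorem \ref{cusps} is proved. \qed

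\subsection{Trivalent singularities}
We prove Theorem \ref{main}. Here {\em bounded} means bounded in terms of $\Si$ alone.

Suppose first that $\rho$ comes from a pencil. In case (a) of Lemma \ref{pencil} there is nothing to prove. In case (b), (D3) gives $K(\rho)\subset\bfQ(e^{\pi i/pqr})$, and $p,q,r$ are bounded.

So assume that $\rho$ does not come from a pencil. The conclusion is invariant under Galois conjugation, so we may assume that $\rho$ is of Hodge type. Let $\cH$ be the set of embeddings $\si$ of $K(\rho)$ for which $\rho^\si$ is of Hodge type. (By (D2), $\rho^\si$ depends up to conjugacy only on the restriction of $\si$ to $K(\rho)$.) For $\si\in\cH$, let $L_\si$ be the class and let $\al(\si)$ be the rotation number of $\wtl C$. By Lemma \ref{key},
\begin{equation}\label{distinct}
L_\si\cdot L_\tau\ne0\qquad\text{for distinct }\si,\tau\in\cH .
\end{equation}
Let $N\geq 1$ be a common multiple of the principal minors of the intersection matrices of the exceptional curves of the types in $\Si$. These minors are non-zero, since the matrices are negative definite.

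\vspace{.2cm}\noindent
(I) {\bf Rotation numbers.} We claim that, for any representation of Hodge type and any component $Z$ of $D$,
\begin{equation}\label{rotation}
N\al_Z=b_Z+c_Z\al\qquad\text{with bounded integers }b_Z,c_Z .
\end{equation}
Let $J$ be the set of exceptional curves with non-trivial monodromy over a given singular point. We need only treat $Z\in J$. For $E\in J$ we have $L\cdot E=0$. By the definition of $L$, this gives
\[
\sum_{E'\in J}\al_{E'}\,E'\cdot E+\al\,\wtl C\cdot E\in\bfZ\qquad(E\in J).
\]
Inverting the matrix $(E'\cdot E)$, we get (\ref{rotation}) with $c_Z$ bounded. Then $b_Z$ is bounded because $\al_Z,\al\in[0,1)$.

\vspace{.2cm}\noindent
(II) {\bf Grouping the exceptional curves.} Let $\cE$ be the set of exceptional curves with $v(E)=3$ and $\rho(\mu_E)=1$. It is the same for all Galois conjugates. Since the singularities are trivalent, $L_\si\cdot E=0$ for all $E\notin\cE$ and $\si\in\cH$.

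For $E\in\cE$, identify $E^\circ$ with $\bfP^1-\{0,1,\infty\}$. By (D3) and (\ref{trace}), the character of $\rho_E$ is determined by three numbers $\pm2\cos\pi\al_Z$. By (\ref{rotation}), for our fixed $\rho$ these lie in a set of bounded cardinality. So $\cE$ splits into a bounded number of {\em packets}, within each of which the $\rho_E$ have the same character. The same then holds for every $\rho^\si$. By Lemma \ref{active} (2), for each $\si\in\cH$ the number $L_\si\cdot E$ depends only on the packet of $E$.

\vspace{.2cm}\noindent
(III) {\bf The cardinality of $\cH$ is bounded.} By Lemma \ref{active} (3) and (\ref{rotation}), for each $\si\in\cH$ and each packet we can choose bounded integers $b,c$ such that
\[
N\,L_\si\cdot E=b+c\,\al(\si)
\]
for all $E$ in the packet. (Take $b=c=0$ if these curves are not active.) Call the list of these pairs the {\em label} of $\si$. The number of possible labels is bounded.

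A label defines two classes $\Lambda_0,\Lambda_1\in H^2(X;\bfQ)$. They are orthogonal to $\wtl C$ and to all $E\notin\cE$, and $\Lambda_0\cdot E=b/N$, $\Lambda_1\cdot E=c/N$ for $E\in\cE$. By (\ref{orth}), every $\si$ with this label satisfies
\[
L_\si=\Lambda_0+\al(\si)\Lambda_1 .
\]
Suppose that three elements of $\cH$ have the same label. If two of them have the same $\al(\si)$, their classes are equal, which contradicts (\ref{distinct}). Otherwise the quadratic polynomial $(\Lambda_0+t\Lambda_1)^2$ has three roots. So $\Lambda_0^2=\Lambda_0\cdot\Lambda_1=\Lambda_1^2=0$, which again contradicts (\ref{distinct}). Thus each label occurs at most twice.

\vspace{.2cm}\noindent
(IV) {\bf The denominator of $\al$ is bounded.} Let $m$ be this denominator. Put $\varepsilon=e^{\pi i/N}$ and $\zeta=e^{\pi i\al/N}$. The order of the root of unity $\zeta$ is at least $m$.

Take an active curve $E$ of $\rho$. After a conjugation, we can lift the monodromies at two punctures of $E^\circ$ to $A,B\in\SL(\bfR)$, with $AB$ corresponding to the third puncture. Write $B=(B_{ij})$. According as $A$ is a rotation matrix of angle $\vartheta$ or $\pm\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, which we can arrange, we have
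\[
\tr[A,B]-2=\Bigl(\sum B_{ij}^2-2\Bigr)\sin^2\vartheta\qquad\text{or}\qquad\tr[A,B]-2=s^2B_{21}^2 .
\]
This is positive, since $A$ and $B$ have no common fixed point.

By (\ref{trace}) and (\ref{rotation}), each of $\tr A$, $\tr B$, $\tr AB$ has the form $\pm(\varepsilon^b\zeta^c+\varepsilon^{-b}\zeta^{-c})$ with bounded $b,c$. By (D3) we get $\tr[A,B]-2=\Psi(\zeta)$. Here $\Psi$ is a Laurent polynomial over $\bfQ(\varepsilon)$, real on the unit circle, which belongs to a finite list depending only on $\Si$. As $\Psi(\zeta)>0$, it is positive on some open arc, and we can fix this arc in advance for each such member of the list.

Let $\si\in\Aut(\bfC)$ fix $\varepsilon$ and send $\zeta$ into this arc. Then $\tr[A^\si,B^\si]>2$. So $\rho^\si$ is not unitary, and $\si$ defines an element of $\cH$. The value
\[
\chi_{\rho^\si}(\mu)=\si(\zeta)^{2N}+\si(\zeta)^{-2N}+2
\]
determines $\si(\zeta)$ up to $4N$ choices. Now the conjugates of a root of unity over the fixed field $\bfQ(\varepsilon)$ become equidistributed on the circle as its order tends to infinity. (This is Weyl's criterion together with the usual bound for Gauss sums.) Hence the number of conjugates of $\zeta$ in the arc tends to infinity with $m$. By (III), $m$ is bounded. For a similar count in the case of Fuchsian triangle groups, see \cite{NV}.

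\vspace{.2cm}\noindent
(V) {\bf Conclusion.} By (\ref{rotation}) and (IV), there is an integer $M$, depending only on $\Si$, such that $M\al_Z\in\bfZ$ for all $Z$. By (D3), the characters of the $\rho_E$, $E\in\cE$, take values in $k=\bfQ(e^{\pi i/M})$. Let $\si\in\Aut(\bfC)$ fix $k$. Then $\rho^\si_E$ and $\rho_E$ have the same character for all $E\in\cE$. Taking $E$ active, we see that $\rho^\si$ is not unitary, so it is of Hodge type. By Lemma \ref{active} (2) and (\ref{orth}), $L_\si=L$. By (\ref{distinct}), $\si$ is the identity on $K(\rho)$. Hence $K(\rho)\subset k$, and Theorem \ref{main} is proved. \qed

\section{A non-torus curve with a dense representation}
\subsection{Artin group of type $H_3$}
The quotient of $\bfC^3$ by the icosahedral reflection group is again $\bfC^3$. Its coordinates $s_1,s_3,s_5$ are invariants of degrees $2,6,10$, and we give them the weights $1,3,5$. The discriminant $\delta(s_1,s_3,s_5)$ is irreducible of weight $15$. The surface $\delta=0$ is singular along the images of the rotation axes of orders $2$, $3$ and $5$, with transversal types $A_1$, $A_2$ and $A_4$. The quadratic invariant $s_1$ does not vanish on a real axis, so each of these three curves has the form $\{s_3=as_1^3,\ s_5=bs_1^5\}$.

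By Brieskorn \cite{Br}, the fundamental group of $\bfC^3-\{\delta=0\}$ is
\[
\langle g_1,g_2,g_3\mid g_1g_2g_1=g_2g_1g_2,\ g_1g_3=g_3g_1,\ (g_2g_3)^2g_2=(g_3g_2)^2g_3\rangle,
\]
and $g_1,g_3$ are the meridians of the two branches along the curve of type $A_1$. Put $\lambda=(3+\sqrt5)/2$ and $t=2-\lambda$, so that $t^2=t+1$. The assignment
\begin{equation}\label{H3}
g_1\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
g_2\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix},\quad
g_3\mapsto\begin{pmatrix}1&\lambda\\0&1\end{pmatrix}
\end{equation}
respects the relations: both sides of the last one become $\left(\begin{smallmatrix}0&\lambda t\\-t&0\end{smallmatrix}\right)$. The image is dense, since it contains $\SL(\bfZ)$. A different link between the icosahedral invariants and the Hilbert modular group of $\bfQ(\sqrt5)$ goes back to Hirzebruch; see \cite{MP}.

\subsection{Example}
Take general homogeneous polynomials $f_1,f_3,f_5$ of degrees $1,3,5$ in $X,Y,Z$, and put
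\[
C_{15}:\ \delta(f_1,f_3,f_5)=0 .
\]

\begin{Theorem}\label{example}
The curve $C_{15}$ is irreducible of degree $15$, with singularities $\{15A_1,15A_2,15A_4\}$. It is not of torus type. Its group has a dense representation, with trace field $\bfQ(\sqrt5)$, which does not come from a pencil.
\end{Theorem}
\begin{proof}
The map $\mathbf f=(f_1,f_3,f_5):\bfC^3\to\bfC^3$ is finite. By Sard's theorem it is transversal, outside the origin, to the strata of $\{\delta=0\}$. So $C_{15}$ is reduced, and its singular points of each of the three types form the transversal intersection of a smooth cubic with a quintic. Distinct components can meet only at the $15$ nodes. By B\'ezout's theorem, a splitting of $C_{15}$ would therefore have a line as one part, and this line would contain $14$ nodes. This is impossible, as the nodes lie on a smooth cubic. A torus decomposition in degree $15$ has type $(3,5)$ and gives a point of multiplicity at least $3$. So there is none.

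Pull back (\ref{H3}) by $\mathbf f$ to the complement of the affine cone over $C_{15}$. The new image has finite index in the old one, so it is dense. The kernel of the surjection from the group of this complement to $G$ is central, so by (D1) we obtain a dense representation $\rho:G\to\PSL(\bfZ[\lambda])$. For some $k\ge1$ its image contains the image of $g_3^kg_2^k$. The squared trace $(2-k^2\lambda)^2$ of this element is irrational, so $K(\rho)=\bfQ(\sqrt5)$.

Suppose that $\rho$ comes from a pencil. By Lemma \ref{pencil}, $C_{15}$ is contained in a member, and a node is not a base point since its local group is abelian. So the two meridians at a node have the same image in $\orb(S)$. But their images under $\rho$ are, up to a simultaneous conjugation, the distinct images of $g_1$ and $g_3$. This is a contradiction.
\end{proof}

\begin{Remark}
In this example the two classes can be written down. Let $e$ and $e'$ be the parts of $\pi^*C_{15}$ over all the points $A_2$ and over all the points $A_4$. Then $e^2=-90$ and $e'^2=-150$. The rotation numbers around the active curves are $(\frac12,\frac13,0)$ at $A_2$. At $A_4$ they are $(\frac12,\frac15,0)$ or $(\frac12,\frac25,0)$, according to the embedding of $\bfQ(\sqrt5)$. So Lemma \ref{active} (3) and (\ref{orth}) give
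\[
L=4H-\tfrac16e-\tfrac3{10}e',\qquad L'=2H-\tfrac16e-\tfrac1{10}e' .
\]
One finds $L^2=L'^2=0$ and $L\cdot L'=1$, in agreement with Proposition \ref{class} and Lemma \ref{key}.
\end{Remark}

\begin{thebibliography}{99}
\bibitem{Bo} S. Boucksom, {\em On the volume of a line bundle}, Internat. J. Math. {\bf 13} (2002), 1043--1063.
\bibitem{Br} E. Brieskorn, {\em Die Fundamentalgruppe des Raumes der regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe}, Invent. Math. {\bf 12} (1971), 57--61.
\bibitem{CL} J. I. Cogolludo-Agust\'{\i}n and A. Libgober, {\em Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. {\bf 697} (2014), 15--55.
\bibitem{CS} K. Corlette and C. Simpson, {\em On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. {\bf 144} (2008), 1271--1331.
\bibitem{Co} G. Cousin, {\em Un exemple de feuilletage modulaire d\'eduit d'une solution alg\'ebrique de l'\'equation de Painlev\'e VI}, Ann. Inst. Fourier {\bf 64} (2014), 699--737.
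\bibitem{Deg} A. Degtyarev, {\em Oka's conjecture on irreducible plane sextics}, I and II, arXiv:math/0701671 and arXiv:math/0702546.
\bibitem{De} P. Deligne, {\em Un th\'eor\`eme de finitude pour la monodromie}, Discrete groups in geometry and analysis, Progr. Math. {\bf 67}, Birkh\"auser, 1987, 1--19.
\bibitem{EV} H. Esnault and E. Viehweg, {\em Lectures on vanishing theorems}, DMV Seminar {\bf 20}, Birkh\"auser, 1992.
\bibitem{Li} A. Libgober, {\em Alexander polynomial of plane algebraic curves and cyclic multiple planes}, Duke Math. J. {\bf 49} (1982), 833--851.
\bibitem{LPT} F. Loray, J. V. Pereira and F. Touzet, {\em Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. {\bf 3} (2016), 263--308.
\bibitem{MP} L. G. Mendes and J. V. Pereira, {\em Hilbert modular foliations on the projective plane}, Comment. Math. Helv. {\bf 80} (2005), 243--291.
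\bibitem{NV} S. Nugent and J. Voight, {\em On the arithmetic dimension of triangle groups}, Math. Comp. {\bf 86} (2017), 1979--2004.
\bibitem{OP} M. Oka and D. T. Pho, {\em Fundamental group of sextics of torus type}, arXiv:math/0010182.
\bibitem{Sc} B. Sc\'ardua, {\em Transversely affine and transversely projective holomorphic foliations}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 30} (1997), 169--204.
\bibitem{To} F. Touzet, {\em On the structure of codimension 1 foliations with pseudoeffective conormal bundle}, arXiv:1404.6985.
\bibitem{Za} O. Zariski, {\em On the problem of existence of algebraic functions of two variables possessing a given branch curve}, Amer. J. Math. {\bf 51} (1929), 305--328.
\end{thebibliography}

\end{document}
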